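\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The Lefschetz hyperplane theorem for generic leaves of codimension one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lefschetz hyperplane section theorem for the leaves of an arbitrary singular holomorphic foliation of codimension one on a projective manifold. If the leaves have dimension $n\ge2$ and $H$ is a general hyperplane, the pair $(\LL,\LL\cap H)$ is $(n-1)$-connected for all but finitely many leaves $\LL$.
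\end{abstract}

\section{Introduction}

Let $\F$ be a singular holomorphic foliation of codimension one on a projective manifold $X\subset\PP^N$ of dimension $n+1$. By a leaf we mean a leaf $\LL$ of the regular foliation on $X-\Sing\F$. It carries its own manifold topology, and subsets such as $\LL\cap H$ are given the topology induced by this one. A leaf need not be closed or of finite topological type, and it may accumulate on $\Sing\F$ in a complicated way.

For a connected projective manifold $Y$ of dimension $n$ and a general hyperplane $H$, Lefschetz theory gives three basic facts:
\begin{itemize}
\item[(i)] $Y$ is simply connected if it is a hypersurface of $\PP^{n+1}$ and $n\ge2$;
\item[(ii)] $Y\cap H$ is connected if $n\ge2$;
\item[(iii)] $Y\cap H$ and $Y$ have the same fundamental group if $n\geq3$.
\end{itemize}
Cerveau \cite[Section 2.10]{Ce} asked when the generic leaves of a foliation behave in the same way. Rodr\'iguez-Guzm\'an \cite{RG} proved (ii) and (iii) for logarithmic foliations on $\PP^{n+1}$ with simple normal crossing polar divisor. He also computed the fundamental groups of their generic leaves, which shows that (i) can fail. His method comes from Simpson \cite{Si} and uses a primitive of the defining form on a covering space. Like the other extensions of Simpson's theorem \cite{CS,Ro,Li}, it requires a closed form. For algebraic leaves one has the theorems of Hamm--L\^e \cite{HL} and Goresky--MacPherson \cite{GM}. In a different setting, Mart\'inez Torres, del Pino and Presas \cite{MPP} proved a Lefschetz theorem for the leaves of nonsingular $2$-calibrated foliations, cut by Donaldson divisors of large degree.

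Our main result shows that (ii), (iii) and their higher analogues need no condition at all on the foliation. We state it for quasi-projective varieties. It includes the holomorphic foliations on projective manifolds, since these are algebraic.

\begin{THM}\label{T1}
Let $X\subset\PP^N$ be a smooth irreducible quasi-projective variety of dimension $n+1$, $n\geq2$, and let $\F$ be an algebraic foliation of codimension one on $X$, with arbitrary singularities. There is a nonempty Zariski open set of hyperplanes $H$ with the following property. For all but finitely many leaves $\LL$, the morphism
\[
\pi_l(\LL\cap H)\rightarrow\pi_l(\LL)
\]
is an isomorphism if $l<n-1$ and an epimorphism if $l=n-1$.
\end{THM}

Exceptional leaves may be present for every general $H$ (Example \ref{cones}). However, they move with $H$, and so we also obtain a statement about each individual leaf.

\begin{THM}\label{T2}
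Let $X,\F$ be as above and let $\LL$ be any leaf. The conclusion of Theorem \ref{T1} holds for $\LL$ and for every hyperplane outside a set of measure zero.
\end{THM}

It follows that a codimension one foliation on $\PP^{n+1}$ and its restriction to a very general plane have the same leaves and holonomy groups, apart from finitely many leaves of the former (Corollary \ref{linear}). We also deduce a connectedness theorem of Fulton--Hansen type for leaves (Corollary \ref{translates}).

To prove these results we remove a hypersurface $\{g=0\}$ containing $\Sing\F$ and study the map $(f,g)$ on the leaves, where $f$ is an equation of $H$. Its critical points, taken on all the leaves at once, form an algebraic surface. The foliation of this surface gives finitely many differential equations in the plane. Only finitely many of their solutions pass through the origin, and these determine the exceptional leaves. On any other leaf, general position moves a disc of dimension less than $n$ away from the shadows of those solutions, and an Ehresmann type argument carries it into $H$. These constructions are modelled on L\^e's polar curves and carousel \cite{Le}. No reduction of singularities is used. The finiteness of the critical locus over the plane is special to codimension one, and we do not know whether Theorem \ref{T2} holds in higher codimension.

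\section{Generic leaves of codimension one foliations}

Let $X,\F$ be as in Theorem \ref{T1} and let $\overline X$ be the closure of $X$ in $\PP^N$. A pair $(Y,Y')$ is \emph{$k$-connected} if, for $l\le k$, every map $(D^l,S^{l-1})\rightarrow(Y,Y')$ is homotopic relative to $S^{l-1}$ to a map into $Y'$. The conclusion of Theorem \ref{T1} says that $(\LL,\LL\cap H)$ is $(n-1)$-connected. The letter $h$ always denotes a linear form, and $H=\{h=0\}$.

The following statement is the core of the paper. Its proof occupies Section 3.

\begin{theorem}[\bf Affine Lefschetz Theorem]\label{affine}
Let $A$ be a homogeneous polynomial of positive degree such that $U=\overline X-\{A=0\}$ is nonempty and contained in $X-\Sing\F$. There are a nonempty Zariski open set $\mathcal U_A$ of linear forms and, for each $h\in\mathcal U_A$, finitely many leaves of $\F|_U$, called \emph{special}, such that:
\begin{itemize}
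\item[a)] if a leaf $\LL$ of $\F|_U$ is not special, then $(\LL,\LL\cap H)$ is $(n-1)$-connected;
\item[b)] the forms $h$ for which a given leaf is special lie in a countable union of locally closed analytic hypersurfaces.
\end{itemize}
If $X,\F,A$ are defined over an algebraically closed subfield of $\C$, then $\mathcal U_A$ can be defined over that subfield.
\end{theorem}

Write $X-\Sing\F$ as a finite union of nonempty sets $U_i=\overline X-\{A_i=0\}$ with $\deg A_i>0$. The theorem applies to each intersection $U_I=\bigcap_{i\in I}U_i$, with $A_I=\prod_{i\in I}A_i$. If $\LL$ is a leaf of $\F$, then $\LL\cap U_I$ is the complement of an analytic subset of $\LL$. So it is either empty or a single leaf of $\F|_{U_I}$.

\begin{definition}
Let $h\in\bigcap_I\mathcal U_{A_I}$. A leaf $\LL$ of $\F$ is \emph{generic} for $h$ if none of the sets $\LL\cap U_I$ is special.
\end{definition}

\begin{proof}[{\bf Proof of Theorems \ref{T1} and \ref{T2}}]
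For a given $h$, all but finitely many leaves are generic. By b), a given leaf is generic for almost every $h$. It therefore suffices to prove that $(\LL,\LL\cap H)$ is $(n-1)$-connected when $\LL$ is generic.

Let $\varphi:(D^l,S^{l-1})\rightarrow(\LL,\LL\cap H)$ with $l\le n-1$. Triangulate $D^l$ so that each simplex is mapped into some $U_i$. For a simplex $\sigma$, let $U_\sigma$ be the intersection of all the $U_i$ containing $\varphi(\sigma)$. If $\sigma'$ is a face of $\sigma$, then $U_{\sigma'}\subset U_\sigma$. We now deform $\varphi$ into $H$ by induction on the skeleta, keeping $S^{l-1}$ fixed and each $\sigma$ inside $\LL\cap U_\sigma$. Each step is possible by a) and the homotopy extension property.
\end{proof}

Below, \emph{very general} means outside a countable union of proper algebraic subsets.

\begin{corollary}\label{linear}
Let $\Lambda\subset\PP^N$ be a very general linear subspace of codimension $c\le n-1$. For all but finitely many leaves $\LL$, the pair $(\LL,\LL\cap\Lambda)$ is $(n-c)$-connected. Moreover $\LL\cap\Lambda$ is a single leaf of the restricted foliation, with the same holonomy group as $\LL$.
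\end{corollary}

\begin{proof}
Let $X,\F$ be defined over a countable algebraically closed field. Write $\Lambda=H_1\cap\dots\cap H_c$, where the coefficients of the $H_i$ are algebraically independent over that field. Put $X_0=X-\Sing\F$. Let $X_i$ be $X_{i-1}\cap H_i$ with its finitely many points of tangency with the foliation removed. By Bertini's theorem $X_i$ is smooth and irreducible. By the last assertion of Theorem \ref{affine}, Theorem \ref{T1} applies to $X_{i-1}$ and $H_i$.

At each step, discard the leaves of $\F$ which contain an exceptional leaf or a point of tangency. For the remaining leaves, $\LL\cap H_1\cap\dots\cap H_i$ is a leaf on $X_i$, and the $i$-th inclusion is $(n-i)$-connected. This proves the first assertion. The holonomy groups agree because $\pi_1(\LL\cap\Lambda)\rightarrow\pi_1(\LL)$ is onto.
\end{proof}

For $X=\PP^{n+1}$ the corollary applies to a very general plane. If $n\ge3$, it also shows that a very general $\PP^3$ computes the fundamental groups of all but finitely many leaves. Deligne's join construction (see \cite{FL}) lets us replace linear spaces by arbitrary subvarieties.

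\begin{corollary}\label{translates}
Let $Y\subset\PP^N$ be smooth, irreducible and quasi-projective, with $n+\dim Y>N$. For very general $\gamma\in\mathrm{GL}_{N+1}(\C)$ and all but finitely many leaves $\LL$, the set $\LL\cap\gamma Y$ is nonempty and connected, and $\pi_1(\LL\cap\gamma Y)\rightarrow\pi_1(\LL)\times\pi_1(Y)$ is onto.
\end{corollary}

\begin{proof}
The variety $\{[x:y]\in\PP^{2N+1}\mid [x]\in X-\Sing\F,\ [y]\in Y\}$ is a $\C^*$-bundle over $(X-\Sing\F)\times Y$. The pull-back of $\F$ to it has codimension one. Its leaves are $\C^*$-bundles over the products $\LL\times Y$, so they have dimension $n+\dim Y+1$. A very general linear subspace of codimension $N+1$ has the form $\{x=\gamma y\}$, and it meets such a leaf in a copy of $\LL\cap\gamma Y$. Now apply Corollary \ref{linear}.
\end{proof}

\begin{example}\label{cones}
Consider the foliation of $\PP^3$ by the quadric cones $x_0x_2+x_3^2+\lambda x_1x_2=0$. It is defined by
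\[
x_1x_2^2\,dx_0-x_2(x_0x_2+x_3^2)\,dx_1-x_1x_3^2\,dx_2+2x_1x_2x_3\,dx_3 .
\]
The vertices $[-\lambda:1:0:0]$ move along the line $\{x_2=x_3=0\}$, which lies in $\Sing\F$. A general plane passes through one vertex and cuts the corresponding cone in two lines. The vertex does not belong to the leaf, so the plane section of that leaf is disconnected. Thus the exceptions in Theorem \ref{T1} cannot be avoided.
\end{example}

\section{Affine Lefschetz Theorem}

In this section $\LL$ is a leaf of $\F|_U$, $a=\deg A$ and $D=\overline X-U$. All vector fields are tangent to $\F$. A homotopy of a map $\varphi$ into $\LL$ will always take place in $\LL$ and be relative to $\varphi^{-1}(H)$. We use the Fubini--Study norms $\|h\|$ and $\|A\|$, which are functions on $\PP^N$.

The proof has three parts. We first push a disc into a thin neighborhood of $H$. We then push it into $H$ away from finitely many points. Finally we treat each of these points.

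\subsection*{Morse theory along the leaves}

The first part follows the idea of Andreotti and Frankel \cite{AF}. The lack of properness on the leaves is compensated by compactness in $U$, as in \cite{MPP}.

\begin{lemma}\label{push}
Let $w$ be a smooth strictly plurisubharmonic function on $U-H$, extended by $+\infty$ on $H$, and let $K\subset U-H$ be compact. There is $\delta>0$ with the following property. For every leaf $\LL$, every $\varphi:D^l\rightarrow\LL$ with $l<n$, and every $\delta'>0$, the map $\varphi$ is homotopic to a map $\varphi_1$ with
\[
w\circ\varphi_1\ge w\circ\varphi-\delta'\ \text{ everywhere},\qquad w\circ\varphi_1\ge w\circ\varphi+\delta\ \text{ on }\varphi_1^{-1}(K).
\]
The same $\delta$ works for all functions which are $C^2$-close to $w$ near $K$.
\end{lemma}

\begin{proof}
In holomorphic coordinates on a plaque, the real Hessian of $w$ has at least $n$ positive eigenvalues. So we can cover $K$ by finitely many foliated charts in $U-H$, with leaf coordinates $(x',x'')\in\mathbb R^n\times\mathbb R^n$, in which the Hessian of $w$ with respect to $x'$ is at least $2c>0$. Take cut-off functions $\chi_i$, compactly supported in these charts, such that the interiors of the sets $\{\chi_i=1\}$ cover $K$.

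In the $i$-th chart, $\{\nabla_{x'}w=0\}$ has real codimension $n$ in each plaque. After an arbitrarily small homotopy, $\varphi$ misses the part of this set lying in $\operatorname{supp}\chi_i$. We then move the image of $\varphi$ along segments, replacing $x'$ by
\[
x'+\rho\chi_i\,\nabla_{x'}w/|\nabla_{x'}w|,
\]
where $\rho>0$ is small and fixed. This increases $w$ by at least $c\rho^2\chi_i^2$.

Do this for each chart in turn. If $\rho$ is small compared with a Lebesgue number of the cover, a point which ends in $K$ was in $\{\chi_i=1\}$ at the $i$-th step, for some $i$. So $\delta=c\rho^2/2$ works, and these choices are stable under $C^2$-small changes of $w$.
\end{proof}

Put $T_c=\{p\in U\mid \|h(p)\|<e^{-c}\|A(p)\|^{1/(4a)}\}$.

\begin{proposition}\label{weak}
For every leaf $\LL$ and every $c$, any map $\varphi:D^l\rightarrow\LL$ with $l<n$ is homotopic to a map into $T_c$.
\end{proposition}

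\begin{proof}
The functions
\[
w_0=-\log\|h\|+\tfrac1{2a}\log\|A\|-c_0,\qquad w_1=-\log\|h\|+\tfrac1{4a}\log\|A\|-c
\]
are strictly plurisubharmonic on $U-H$, and so is $w_\theta=(1-\theta)w_0+\theta w_1$ for $0\le\theta\le1$. Choose $c_0$ so that $w_0\circ\varphi>0$. On $K=\{w_0\ge0\ge w_1\}$ both $\|A\|$ and $\|h\|$ are bounded below, so $K$ is compact in $U-H$. If $\theta<\theta'$, then $K$ contains the set $\{w_\theta>0\ge w_{\theta'}\}$.

Take $\delta$ from Lemma \ref{push}, valid for all the $w_\theta$. Suppose that $w_\theta\circ\varphi>0$, that $\theta'>\theta$, and that $|w_{\theta'}-w_\theta|<\delta$ on $K$. The lemma gives a homotopic map $\varphi_1$ with $w_\theta\circ\varphi_1>0$ everywhere and $w_\theta\circ\varphi_1>\delta$ on $\varphi_1^{-1}(K)$. Hence $w_{\theta'}\circ\varphi_1>0$. After finitely many steps we reach $\theta=1$.
\end{proof}

\subsection*{Polar theory}

Let $x$ be a linear form and $p\in U$ a point with $x(p)\ne0$. The vanishing of $d(A/x^a)$ on $T_p\F$ imposes $n$ independent linear conditions on $x$. So for general $x$ it occurs on a set of dimension at most one. Fix homogeneous coordinates $x_0,\dots,x_N$ which all have this property.

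In the chart $\{x_k\neq0\}=\C^N$, with its Euclidean metric, put
\[
f=h/x_k,\qquad g=A/x_k^a,\qquad G=(f,g).
\]
Let $C_k$ be the set of points of $U$ in this chart where $dg$ vanishes on $T\F$. Outside $C_k$, the bundle $E=T\F\cap\ker dg$ has rank $n-1$. The \emph{polar locus} $S$ is the set of points outside $C_k$ where $df|_E=0$. At a point outside $C_k\cup S$, let $v$ be the shortest vector of $E$ with $df(v)=1$. It depends smoothly on the point, and $|v|=1/\|df|_E\|$.

\begin{lemma}\label{general}
For $h$ in a nonempty Zariski open set, the following hold.
\begin{itemize}
\item[a)] $H$ is tangent to $\F$ at finitely many points of $U$. Near each of them there are coordinates $(u_1,\dots,u_n,\tau)$ in which $\F=\{d\tau=0\}$ and $f=\tau+\sum u_i^2$.
\item[b)] For each $k$, the set $H\cap D$ is disjoint from $\overline{C_k}$. There is a finite set $\Sigma_k\subset H\cap D$ such that $v$ is defined and bounded on $U$ near every other point of $H\cap D\cap\{x_k\ne0\}$.
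\end{itemize}
\end{lemma}

\begin{proof}
The pairs $(p,H)$ with $p\in U\cap H$ and $T_p\F\subset T_pH$ form a smooth variety of dimension $N$. Its projection to the dual projective space is \'etale over a general $H$. In foliated coordinates, this means that $(u,\tau)\mapsto(\partial f/\partial u,f)$ has invertible differential at each point of tangency. The Morse lemma with parameters gives a).

The set $\overline{C_k}\cap D$ is finite, so a general $H$ avoids it. The pairs $(p,H)$ with $p\in H$ and $E_p\subset T_pH$ form a variety $\mathcal N$ of dimension $(n+1)+(N-n)=N+1$. Thus $\overline{\mathcal N}-\mathcal N$ has dimension at most $N$, and for general $H$ the set
\[
\Sigma_k=\{q\in D\mid(q,H)\in\overline{\mathcal N}\}
\]
is finite. Suppose that $p_i\rightarrow q\in H\cap D\cap\{x_k\ne0\}$ and $\|df|_{E_{p_i}}\|\rightarrow0$. Small corrections of $f$ by affine functions give hyperplanes $H_i\rightarrow H$ with $(p_i,H_i)\in\mathcal N$. Hence $q\in\Sigma_k$, which proves b).
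\end{proof}

We write $g=z^m$ and $z=e^\zeta$ for a suitable integer $m$. A prime will denote $\partial/\partial\zeta=z\,\partial/\partial z$.

\begin{lemma}\label{polar}
For $h$ in a nonempty Zariski open set, there are an integer $m\ge4a$, a bidisc $B=\{|f|<\rho,\ |z|<\rho_1\}$ and finitely many holomorphic maps $\sigma_j:B-\{z=0\}\rightarrow S$ with the following properties.
\begin{itemize}
\item[a)] $G\circ\sigma_j=(f,z^m)$, and the images of the $\sigma_j$ cover the part of $S$ where $|f|<\rho$ and $|g|<\rho_1^m$. The rotation $z\mapsto e^{2\pi i/m}z$ permutes the $\sigma_j$.
\item[b)] Near each point in the image of $\sigma_j$ there are coordinates $(u_1,\dots,u_{n-1},z,\tau)$ in which
\[
\F=\{d\tau=0\},\qquad f=\Phi(z,\tau)+\textstyle\sum u_i^2,\qquad\partial\Phi/\partial\tau\ne0 .
\]
\item[c)] We have $\Phi'=s_j(\Phi,z)$, where $s_j(f,z)$ is the product of a power $z^{\mu_j}$, $\mu_j\in\mathbb Z$, and a holomorphic unit on $B$.
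\end{itemize}
\end{lemma}

\begin{proof}
Write $f=\ell-\ell_0$, with $\ell$ a linear form on $\C^N$ and $\ell_0\in\C$. The pairs $(\ell,p)$ with $\ell|_{E_p}=0$ form a smooth irreducible variety $\mathcal S$ of dimension $N+2$. Define a regular function $s$ on $\mathcal S$ by the relation $d\ell=s\,dg/g$ on $T_p\F$. It is not identically zero. The map
\[
\mathcal S\rightarrow\C^N\times\C\times\C,\qquad(\ell,p)\mapsto(\ell,\ell(p),g(p))
\]
is a map between varieties of the same dimension. So, outside a hypersurface $\{\Theta=0\}$ of the target, it is a finite \'etale covering (possibly empty) on which $s$ has no zeros. Remove from $\Theta$ all factors equal to the last coordinate, and call the result $\Theta_1$. We require that $\Theta_1(\ell,\ell_0,0)\ne0$. This is a nonempty Zariski open condition.

Over a small polydisc centered at $(\ell,\ell_0,0)$, the covering is then finite and unramified outside $\{g=0\}$. It becomes trivial after the substitution $g=z^m$, for $m$ sufficiently divisible. Let the $\sigma_j$ be all its sections, with $\ell$ fixed. This gives a).

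Take foliated coordinates $(u,z,\tau)$, so that $S=\{\partial f/\partial u=0\}$. The \'etale condition says that $(\partial f/\partial u,f,z)$ has invertible differential along $S$. Hence $\partial^2f/\partial u^2$ is nondegenerate and $\partial f/\partial\tau\ne0$. The Morse lemma with parameters gives b).

Finally $s_j=m\,s\circ\sigma_j$. Since $s$ is integral over the ring of regular functions on $\{\Theta\ne0\}$, the function $s_j$ is meromorphic along $z=0$. It has no zeros or poles elsewhere, and c) follows.
\end{proof}

Thus $\sigma_j$ maps the solutions of the differential equation $f'=s_j(f,z)$ into leaves of $\F$. After shrinking $B$, there are two cases.
\begin{itemize}
\item If $\mu_j\le0$, then $|s_j|$ is bounded below by a positive constant.
\item If $\mu_j\ge1$, the equation $df/dz=s_j/z$ is regular. It has a unique solution $R_j(z)$ with $R_j(0)=0$. This solution vanishes to order $\mu_j$, and
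\begin{equation}\label{slope}
s_j(f,z)=R_j'(z)+O(z)\,(f-R_j(z)).
\end{equation}
\end{itemize}
We take $\rho_1$ so small that each $R_j$ is defined on $|z|<\rho_1$, with $|R_j|<\rho$ and $|R_j|$ increasing along radii.

\begin{definition}
A leaf is \emph{special} if, in one of the $N+1$ charts, it contains one of the curves $z\mapsto\sigma_j(R_j(z),z)$. We let $\mathcal U_A$ be the set of forms which satisfy Lemmas \ref{general} and \ref{polar} in all the charts.
\end{definition}

There are finitely many special leaves. The coordinates $x_k$ and the open conditions above can all be chosen over any algebraically closed field of definition of $X,\F,A$.

We can already prove Theorem \ref{affine} b). The sections $\sigma_j$ were constructed over a polydisc in which $\ell$ and $\ell_0$ also vary. So, for a fixed small $z_1\ne0$, the point $p_j(h)=\sigma_j(R_j(z_1),z_1)$ depends holomorphically on $h$, locally on $\mathcal U_A$. Changing $\ell_0$ changes the initial condition of a regular differential equation. Therefore the value of $\ell$ at $p_j(h)$ has nonzero derivative with respect to $\ell_0$. Since $\partial\Phi/\partial\tau\ne0$, the map $h\mapsto p_j(h)$ is transverse to $\F$. A leaf meets a foliated chart in countably many plaques, and b) follows.

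From now on we fix $h\in\mathcal U_A$. Let $\Sigma\subset H\cap\overline X$ be the union of the $\Sigma_k$ and of the points of tangency. It is a finite set.

\begin{lemma}\label{localize}
Let $V$ be a neighborhood of $\Sigma$ in $\overline X$. If $c$ is large, every map $D^l\rightarrow\LL\cap T_{c+1}$ is homotopic to a map into $H\cup(V\cap T_c)$.
\end{lemma}

\begin{proof}
Choose neighborhoods $V_0\Subset V_1\Subset V_2\Subset V$ of $\Sigma$. Near each point of $(H\cap\overline X)-V_0$ there is a bounded vector field $v_1$ on $U$ such that $df(v_1)=1$ and $dg(v_1)/g$ is bounded. At points of $U$ this holds by transversality. At points of $D$ we take $v_1=v$. Gluing the fields $-fv_1$ by a partition of unity, we get a field $\xi$ which vanishes on $H$ and satisfies
\[
|\xi|=O(\|h\|),\qquad\xi(\log\|h\|)=-1+O(\|h\|),\qquad\xi(\log\|A\|)=O(\|h\|).
\]
For large $c$, a trajectory starting in $T_{c+1}-V_1$ has length $O(e^{-c})$, and $\log\|A\|$ varies along it by $O(e^{-c})$. So it avoids $V_0$, stays in a compact subset of $U$ and in $T_c$, and converges in its leaf to a point of $H$. The convergence is uniform. Flow each point for a time in $[0,\infty]$ which depends continuously on the point, and which equals $0$ on $V_1$ and $\infty$ outside $V_2$. This is the required homotopy.
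\end{proof}

\subsection*{Ehresmann type result}

Fix $q\in\Sigma\cap D$ and a chart $\{x_k\ne0\}$ containing $q$. Let $P_1,\dots,P_r$ be the distinct functions among the $R_j$, and put $P_0=0$. Define
\[
\mathcal O=\bigl\{(f,\zeta)\ \big|\ |f|<|z|\text{ and the segment $[0,f]$ contains none of }P_1(z),\dots,P_r(z)\bigr\}.
\]
Starting from a point of $\mathcal O$, we construct a family of curves which ends at $\{f=0\}$ and is never tangent to the polar directions $s_j$. The $P_i$ may be tangent to one another to high order, so the curves have to follow their successive scales.

\begin{lemma}\label{curves}
Let $\delta>0$. To each $(f_0,\zeta_0)\in\mathcal O$ with $b=-\re\zeta_0$ large enough one can attach holomorphic functions $Q_t(\zeta)$, $0\le t\le2$, and an open half-plane $\Pi\ni\zeta_0$ such that:
\begin{itemize}
\item[a)] $Q$ is smooth in $(f_0,\zeta_0,t,\zeta)$ for $t\le1$ and for $t\ge1$. It is unchanged when $\zeta_0$ and $\zeta$ are both translated by $2\pi i/m$.
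\item[b)] $Q_0(\zeta_0)=f_0$ and $Q_2=0$. If $f_0=0$, then $Q_t=0$ for all $t$.
\item[c)] On $\Pi$ we have $|z|<\delta$, $|Q_t|<\delta$ and $s_j(Q_t,z)\ne Q_t'$ for all $j$.
\item[d)] Put $w_j=\partial_tQ/(s_j(Q,z)-Q')$. Suppose that a path $\zeta:[0,t_1)\rightarrow\Pi$ starts at $\zeta_0$ and that $\dot\zeta$ is at each time a convex combination of $0$ and the $w_j$. Then the path stays in a compact subset of $\Pi$, and $\int|\partial_tQ|\,dt<\delta$ along it.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $M\ge2$ larger than all the orders $\ord(P_i-P_{i'})$, $i\ne i'$. We shall choose $0<\lambda<1$, then $0<\varepsilon\le\lambda/10$, and then take $b$ large. The symbol $o(\cdot)$ refers to $b\rightarrow\infty$. The constants in $O(\cdot)$ do not depend on $\lambda,\varepsilon,b$. Put
\[
z_0=e^{\zeta_0},\qquad\tilde\zeta=\zeta-i\operatorname{Im}\zeta_0,\qquad\Pi=\{\re\zeta<-\lambda b\}.
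\]

\emph{Step 1: the curves.} Choose a smooth function $\eta:\mathbb R\rightarrow[1,M]$, with derivative between $0$ and $3$, as follows. For each integer $l\in[1,M]$, the value $\eta(\nu)$ equals $l$ if $|\nu-l|\le\varepsilon$, and it lies between $\nu$ and $l$ if $|\nu-l|\le2\varepsilon$. At all other points of $[1,M]$ it equals $\nu$. Also choose a smooth $\psi\ge0$ which equals $1$ on $[0,r+1]$ and $0$ on $[r+2,\infty)$.

For $|y|<2|z_0|$ and $0\le i\le r$, put
\[
d_i=|y-P_i(z_0)|,\qquad d=\Bigl(\sum_i d_i^{-2}\Bigr)^{-1/2},\qquad\nu=-\frac{\log d}{b},\qquad\kappa=\eta(\nu),
\]
and $\chi_i=\psi(d_i/d)/\sum_{i'}\psi(d_{i'}/d)$. Note that $d\le\min d_i\le\sqrt{r+1}\,d$. Define
\begin{equation}\label{Q}
Q^y(\zeta)=\sum_i\chi_iP_i(z)+\Bigl(y-\sum_i\chi_iP_i(z_0)\Bigr)e^{\kappa(\zeta-\zeta_0)} .
\end{equation}
For large $b$, the discs $\Delta_i=\{d_i\le|z_0|^M\}$ are disjoint. On $\Delta_i$ we have $\kappa=M$ and $\chi_i=1$, so that
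\begin{equation}\label{thin}
Q^y=P_i(z)+(y-P_i(z_0))(z/z_0)^M .
\end{equation}
In particular $Q^y$ is smooth in $y$, also at the centers of the discs.

Let $\Psi$ be the smooth self-map of $\C-\{P_1(z_0),\dots,P_r(z_0)\}$ defined as follows. It is the identity outside $\Delta_1,\dots,\Delta_r$. In each of these punctured discs it pushes points radially outwards into the annulus $\frac12|z_0|^M\le d_i\le|z_0|^M$, by a fixed monotone function of $d_i/|z_0|^M$. Put
\[
y(t)=(1-t)f_0+t\Psi(f_0)\quad(t\le1),\qquad y(t)=\Psi((2-t)f_0)\quad(t\ge1),
\]
and $Q_t=Q^{y(t)}$. These paths are defined because $(f_0,\zeta_0)\in\mathcal O$. Property b) is clear. Property a) holds because the construction is symmetric in $P_1,\dots,P_r$.

\emph{Step 2: estimates outside the discs.} Suppose that $y$ lies in no $\Delta_i$ and that $\zeta\in\Pi$. Then $1-o(1)\le\nu\le M+o(1)$ and $|\nu-\kappa|\le2\varepsilon$. Put
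\[
Y=d\,|e^{\kappa(\zeta-\zeta_0)}|=|z_0|^{\nu-\kappa}|z|^\kappa\le|z_0|^{-2\varepsilon}|z|=o(1).
\]
For an integer $l\in[1,M]$ we claim that
\begin{equation}\label{scales}
\begin{array}{ll}
Y=o(|z|^l)&\text{if }l\le\nu-\varepsilon,\\
|z|^l=o(Y)&\text{if }l\ge\nu+\varepsilon,\\
\kappa=l\ \text{ and }\ |z|^l(|z|+|z_0|)=o(Y)&\text{if }|l-\nu|<\varepsilon.
\end{array}
\end{equation}
Indeed, write $|z|=|z_0|^\gamma$ with $\gamma>\lambda$. Then $Y/|z|^l$ is $|z_0|$ raised to the power $(\nu-\kappa)+\gamma(\kappa-l)$. In the first case, either $l\le\kappa\le\nu$ and this exponent is at least $\lambda\varepsilon$, or $\kappa-l\ge1/2$ and it is at least $\lambda/2-2\varepsilon>0$. The second case is symmetric. The third follows from $\lambda>\varepsilon$.

Let $P_*$ be one of the $P_i$ for which $d_i$ is minimal. Call $P_i$ \emph{outer} if $\ord(P_i-P_*)\le\nu-\varepsilon$, and \emph{inner} otherwise. If $P_i$ is outer, then $Y=o(|P_i-P_*|)$. Taking $\zeta=\zeta_0$ shows that $d=o(d_i)$, so $\chi_i$ vanishes near $y$. If $P_i$ is inner, the last two lines of (\ref{scales}) show that
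\[
K_i=(P_i-P_*)(z)-(P_i-P_*)(z_0)\,e^{\kappa(\zeta-\zeta_0)}
\]
satisfies $K_i=o(Y)$ and $K_i'=o(Y)$. Put $W_i=(y-P_i(z_0))e^{\kappa(\zeta-\zeta_0)}$, so that $|W_i|\ge Y$. For inner $P_i$, formula (\ref{Q}) gives
\[
Q-P_i=W_i+o(Y),\qquad(Q-P_i)'=\kappa W_i+o(Y).
\]
In particular $Q-P_*$ and its derivative are $O(Y)$, so $Q$ and $Q'$ are $o(1)$. Using (\ref{slope}), we find
\begin{equation}\label{denominator}
\begin{array}{ll}
s_j(Q,z)-Q'=-\kappa W_i\,(1+o(1))&\text{if $\mu_j\geq1$ and $R_j=P_i$ is inner},\\[2pt]
Y=o(|s_j(Q,z)-Q'|)&\text{for all other }j.
\end{array}
\end{equation}
In the second line, either $|s_j|$ is bounded below, or $R_j$ is outer and $s_j(Q,z)-Q'$ has the size of $|R_j-P_*|$.

Now put $\beta=|\dot y|/d$ and $\tilde\beta=\beta\,(1+|\tilde\zeta|/b)$. We have $\dot\chi_i=O(\beta)$, $\dot\kappa=O(\beta/b)$, $\sum\dot\chi_i=0$ and $\zeta-\zeta_0=\tilde\zeta+b$. Therefore
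\begin{equation}\label{numerator}
\partial_tQ=e^{\kappa(\zeta-\zeta_0)}\Bigl[\dot y+\dot\kappa\,(\tilde\zeta+b)\Bigl(y-\sum_i\chi_iP_i(z_0)\Bigr)\Bigr]+\sum_i\dot\chi_iK_i=O(Y\tilde\beta).
\end{equation}
Thus $w_j=O(\tilde\beta)$ for all $j$, and $w_j=o(\tilde\beta)$ in the second case of (\ref{denominator}).

We need more precision when $\operatorname{dist}(\nu,\mathbb Z)>2\varepsilon$. Then $\kappa=\nu$, and every inner $P_i$ satisfies $|P_i(z_0)-P_*(z_0)|=o(d)$. Put $\alpha_i=\arg(y-P_i(z_0))$. Since $\log d=-b\kappa$, for inner $P_i$ we get
\[
\frac{\dot y}{y-P_i(z_0)}=-b\dot\kappa+\sqrt{-1}\,\dot\alpha_i+o(\beta).
\]
The terms $b\dot\kappa$ cancel in (\ref{numerator}). In the first case of (\ref{denominator}) this leaves
\begin{equation}\label{speed}
w_j=-\frac{\dot\kappa}{\kappa}\,\tilde\zeta+O(|\dot\alpha_i|)+o(\tilde\beta).
\end{equation}

\emph{Step 3: estimates in the discs.} Suppose that $y\in\Delta_i$. By (\ref{slope}) and (\ref{thin}), $s_j(Q,z)-Q'$ equals $-(M+O(z))(Q-P_i)$ if $R_j=P_i$. In this case $i\ge1$, so $y\ne P_i(z_0)$. For every other $j$, its modulus is at least a constant times $|z|^{M-1}$. Together with Step 2, this proves c). Moreover
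\begin{equation}\label{speedthin}
w_j=-\frac{1+o(1)}{M}\,\frac{\dot y}{y-P_i(z_0)}\ \text{ if }R_j=P_i,\qquad w_j=o\Bigl(\frac{|\dot y|}{|z_0|^M}\Bigr)\ \text{ otherwise}.
\end{equation}
The part of the path $y(t)$ inside the discs has length $O(|z_0|^M)$.

\emph{Step 4: proof of d).} For $t\le1$, the point $y$ is either constant or moves radially outwards in a disc. In the latter case $\dot y/(y-P_i(z_0))$ is nonnegative and has finite integral. By (\ref{speedthin}), $\tilde\zeta+b$ is then $o(1)$ plus an integral of numbers with argument $\pi+o(1)$. So for $t\le1$ the path $\tilde\zeta$ is bounded, and
\[
|\tilde\zeta|\ge b/2,\qquad|\arg(-\tilde\zeta)|\le1/10 .
\]

For $t\ge1$, the part of the path $y(t)$ outside the discs lies on a line. Along a line, each $\alpha_i$ has total variation at most $\pi$, and
\[
\int_{c_1\le d_i\le c_2}\frac{|dy|}{d_i}=O\bigl(1+\log(c_2/c_1)\bigr).
\]
Hence $\int\beta\,dt=O(b)$ outside the discs. The contribution of the times at which $\operatorname{dist}(\nu,\mathbb Z)\le2\varepsilon$ is $O(\varepsilon b+1)$. Along the line, $d^2$ is a rational function of bounded degree, and $\kappa=M$ in the discs. So $\int|\dot\kappa|\,dt\le\Gamma$, where $\Gamma$ depends only on $r$ and $M$. Finally, in $\Delta_i$ with $i\ge1$ we now have $d_i\ge|z_0|^M/2$, so the speeds (\ref{speedthin}) have integral $O(1)$.

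Combining these bounds with (\ref{speed}), we obtain
\[
|\dot\zeta+\theta\dot\kappa\tilde\zeta|\le\mathcal E(t)\,(1+|\tilde\zeta|/b),\qquad0\le\theta(t)\le1,\qquad\int\mathcal E\,dt=O(\varepsilon b).
\]
Since $|\tilde\zeta|\ge\lambda b$ on $\Pi$, the derivative of $\log(-\tilde\zeta)$ is the real number $-\theta\dot\kappa$ plus a term whose modulus has integral $O(\varepsilon/\lambda)$. Choose $\lambda=e^{-\Gamma}/4$, and then $\varepsilon$ so small that this integral is at most $1/10$. Then $\tilde\zeta$ remains bounded, and
\[
|\arg(-\tilde\zeta)|\le1/5,\qquad|\tilde\zeta|\ge\tfrac12e^{-\Gamma-1/10}\,b .
\]
Thus $\re\zeta\le-\frac32\lambda b$, and the path stays in a compact subset of $\Pi$.

Along the path $|\tilde\zeta|\le2\log(1/|z|)$. So by (\ref{numerator}) the integral of $|\partial_tQ|$ outside the discs is $O(b\,|z_0|^{\lambda-2\varepsilon})$. By (\ref{thin}), inside the discs it is $O(|z_0|^{\lambda M})$. Both are $o(1)$.
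\end{proof}

We now lift these motions to the leaves. Let $\Omega(\varrho)\subset\C^N$ be the closed ball of radius $\varrho$ centered at $q$. Fix $\varrho$ so that $\Omega(4\varrho)$ misses $\overline{C_k}$ and contains no point of $\Sigma_k-\{q\}$. Put
\[
W=U\cap\Omega(4\varrho)\cap\{|f|<\rho,\ |z|<\rho_1\}.
\]
Note that $D=\overline X\cap\{g=0\}$ in this chart. By Lemma \ref{general} b) and compactness, after shrinking $B$ there is a constant $C$ such that
\begin{equation}\label{shell}
v\text{ is defined and }|v|\le C\quad\text{on }W-\operatorname{int}\Omega(2\varrho).
\end{equation}

\begin{proposition}\label{ehresmann}
There is $b_0$ with the following property. Let $\LL$ be any leaf and $\varphi$ a map from a compact space to $\LL\cap W\cap\Omega(3\varrho)$. Suppose that $(f,\zeta)\in\mathcal O$ and $|z|<e^{-b_0}$ on the image of $\varphi$. Then $\varphi$ is homotopic to a map into $H$.
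\end{proposition}

\begin{proof}
Near a point of $S\cap W$, use the coordinates of Lemma \ref{polar} b). There $s_j(f,z)-\Phi'=I\sum u_i^2$ for a holomorphic function $I$. The vector field
\[
z\frac\partial{\partial z}+\frac I2\sum u_i\frac\partial{\partial u_i}
\]
is tangent to $\F$. The form $d\zeta$ takes the value $1$ on it, and $df$ takes the value $s_j(f,z)$.

Cover $S\cap W$ by such charts, contained in $\Omega(2\varrho)$. In the chart with index $\alpha$, denote this field by $v_\alpha$ and the function $s_j(f,z)$ by $s_\alpha$. Let $\vartheta_0,\vartheta_\alpha$ be a partition of unity on $W$ subordinate to $W-S$ and to these charts.

Take $\delta<\min(\rho,\rho_1,\varrho/C)$ in Lemma \ref{curves}. Given a point $p_0$ in the image of $\varphi$, put $f_0=f(p_0)$, choose $\zeta_0$ with $e^{m\zeta_0}=g(p_0)$, and solve
\[
\dot p=\partial_tQ_t(\zeta)\Bigl[\vartheta_0v+\sum_\alpha\frac{\vartheta_\alpha v_\alpha}{s_\alpha-Q_t'(\zeta)}\Bigr],\qquad p(0)=p_0 .
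\]
Here $\zeta$ is the continuous determination of $\frac1m\log g(p)$ which starts at $\zeta_0$. The derivative of $f(p)-Q_t(\zeta)$ along a solution is
\[
(df-Q'\,d\zeta)(\dot p)-\partial_tQ=\partial_tQ\,\Bigl(\vartheta_0+\sum_\alpha\vartheta_\alpha\Bigr)-\partial_tQ=0 .
\]
So $f(p)=Q_t(\zeta)$ for all $t$. The denominators therefore do not vanish, and $\dot\zeta$ is a convex combination of $0$ and the $w_j$. By Lemma \ref{curves} d), $\zeta$ stays in a compact subset of $\Pi$, so $g$ stays away from $0$. Outside $\Omega(2\varrho)$ the equation reads $\dot p=\partial_tQ\cdot v$. By (\ref{shell}), the solution travels a distance less than $\varrho$ there, so it cannot reach the boundary of $\Omega(4\varrho)$.

The solution thus exists up to $t=2$, when it lies in $H$. It is constant if $p_0\in H$. By Lemma \ref{curves} a) it does not depend on the choice of $\zeta_0$. Since the equation restricts to a smooth one on $\LL$, the solution depends continuously on $p_0\in\LL$. This is the required homotopy.
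\end{proof}

\subsection*{The proof of Theorem \ref{affine}}

We keep the notation of the previous subsection. The \emph{shadow} is the closed subset of $W$ on which $f\in[1,\infty)\cdot P_i(z)$ for some $i\ge1$. It does not depend on the choice of the root $z$, and it is disjoint from $H$. A point of $W$ with $|f|<|z|$ satisfies $(f,\zeta)\in\mathcal O$ exactly when it is not in the shadow. The next lemma is the only place where special leaves have to be excluded.

\begin{lemma}\label{shadow}
The point $q$ has a neighborhood $V_q$ in $\overline X$ with the following property. Let $\LL$ be a leaf which is not special, and $Z$ a compact polyhedron of dimension at most $n-1$. Then every map $\varphi:Z\rightarrow\LL\cap V_q\cap\{|f|<|z|\}$ is homotopic to a map into $H$.
\end{lemma}

\begin{proof}
Take $V_q$ open in $\overline X$, contained in $\Omega(2\varrho)$, and so small that on it
\[
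|f|<\min(\rho,\varrho/C),\qquad|z|<\min(\rho_1,e^{-b_0}).
\]
We will move $\varphi$ off the shadow and then apply Proposition \ref{ehresmann}.

Let $\Xi$ be the set of points of $\LL\cap S$ which lie in the shadow. We claim that $\Xi$ is contained in a countable union of smooth real arcs and points. Indeed, $\LL\cap S\cap W$ is covered by countably many complex curves, each of which is the image under some $\sigma_j$ of a solution of $f'=s_j(f,z)$. The claim holds on such a curve unless some $f/P_i$ is a real constant $c\ge1$ on it. In that case $cP_i$ solves the equation on the whole set $\{0<|z|<\rho_1,\ |cP_i|<\rho\}$, which is connected. Letting $z\rightarrow0$ gives $\mu_j\ge1$, and then $cP_i=R_j$ by uniqueness. So $\LL$ would be special, which proves the claim.

Let $\xi$ be the gradient of $-|f|^2/2$ along $E$. Then
\[
dg(\xi)=0,\qquad df(\xi)=-f\,\|df|_E\|^2 .
\]
The flow of $\xi$ fixes $H$ pointwise, preserves $g$ and $\arg f$, and does not increase $|f|$. So a trajectory which is outside the shadow stays outside. By (\ref{shell}), a trajectory starting in $V_q$ travels at most $C|f|<\varrho$ outside $\Omega(2\varrho)$. Hence it stays in a compact subset of $W\cap\Omega(3\varrho)$ and exists for all positive time.

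Suppose that a trajectory in $\LL$ stays in the shadow forever. Its limit set is connected, and consists of zeros of $\xi$ in one fiber of $G$ on which $f\ne0$. These zeros are points of $S$, so they are finite in number. Hence the trajectory converges to one of them. It eventually lies in a single plaque around that point, so its limit belongs to $\Xi$.

By Lemma \ref{polar} b), each point of $\Xi$ is a nondegenerate critical point of $|f|^2$ on its level set of $g$ in $\LL$, and its index is $n-1$. Its stable manifold has real dimension $n-1$ and varies smoothly with the point. So the points of $\LL\cap V_q$ which never leave the shadow lie in a countable union of smooth images of manifolds of real dimension at most $n$.

Since $(n-1)+n<2n=\dim_{\mathbb R}\LL$, Sard's theorem gives an arbitrarily small homotopy after which $\varphi$ misses these points. It can be supported near the preimage of the shadow, and hence away from $\varphi^{-1}(H)$. By compactness of $Z$, the flow of $\xi$ then carries the whole image of $\varphi$ out of the shadow in finite time. The resulting map satisfies the hypotheses of Proposition \ref{ehresmann}.
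\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{affine}}]
Only a) remains to be proved. Let $\LL$ be a leaf which is not special, and let $\varphi:(D^l,S^{l-1})\rightarrow(\LL,\LL\cap H)$ with $l\le n-1$.

For $q\in\Sigma\cap D$, take $V_q$ from Lemma \ref{shadow}. For a point of tangency $q\in\Sigma\cap U$, take $V_q=\{|u|<\epsilon,\ |\tau|<\epsilon^2\}$ in the coordinates of Lemma \ref{general} a). We may assume that the $V_q$ are disjoint. Choose smaller neighborhoods $V_q^0\Subset V_q$.

By Proposition \ref{weak} and Lemma \ref{localize}, we may assume that the image of $\varphi$ lies in
\[
H\cup\Bigl(T_c\cap\bigcup_qV_q^0\Bigr),
\]
with $c$ as large as we wish. For $q\in D$, we have $|f|=O(e^{-c}|g|^{1/(4a)})$ on $T_c\cap V_q$. Since $m\ge4a$, it follows that $|f|<|z|$ there when $c$ is large.

Take a subpolyhedron $Z_q\subset D^l$ which is a neighborhood of $\varphi^{-1}(\overline{V_q^0})$ and is mapped into $V_q$. The frontier of $Z_q$ in $D^l$ is mapped into $H$, and so is the complement of $\bigcup_qZ_q$. It therefore suffices to deform each $\varphi|_{Z_q}$ into $H$, relative to that frontier and to $Z_q\cap S^{l-1}$.

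For $q\in D$, this is Lemma \ref{shadow}. For a point of tangency, each component of $Z_q$ is mapped into one plaque. This plaque is a ball, and it meets $H$ in $\{\sum u_i^2=-\tau,\ |u|<\epsilon\}$. That set is a cone if $\tau=0$, and otherwise it has the homotopy type of $S^{n-1}$. In both cases the pair formed by the plaque and its intersection with $H$ is $(n-1)$-connected, so the deformation exists. Hence $(\LL,\LL\cap H)$ is $(n-1)$-connected.
\end{proof}

\end{document}
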